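\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\OP}{O_{\mathbb P}}
\newcommand{\av}{\operatorname{av}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Optimal global rigidity for Plancherel partitions\\ and other determinantal processes on a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
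\maketitle

\begin{abstract}
We show that the uniform distance between a Plancherel random Young diagram with $n$ boxes and the Logan--Shepp--Vershik--Kerov limit shape is $\frac1\pi(\log n-\frac32\log\log n)$, up to a tight error. A corresponding result holds on every scale between the Airy edge and the whole diagram. We derive this from a general theorem, which establishes the Fyodorov--Hiary--Keating asymptotics, up to tightness, for counting functions of determinantal processes on a lattice. It also gives the largest height fluctuation along a line in the liquid region of the Aztec diamond, and in translation invariant lozenge tilings.
\end{abstract}

\section{Introduction}

\paragraph{Counting functions and global rigidity.}
Charlier and Claeys \cite{CC1} computed the joint exponential moments of the counting function of the Airy point process at any number of points far from the edge. Their formula shows that this function, centered by $\frac2{3\pi}|x|^{3/2}$, resembles a logarithmically correlated Gaussian field. One motivation they give is the problem of global rigidity: how far can a counting function deviate from its deterministic approximation?

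The Airy process is the edge limit of three classical families of models: random matrices, random partitions and random tilings. Much is known about global rigidity for the first family. This paper treats the other two, where the particles live on a lattice.

\paragraph{Extreme values.}
We write $\OP(1)$ for a tight family of random variables, and set
\[
\m(k)=\frac1\pi\Big(\log k-\frac34\log\log k\Big).
\]
The predictions of \cite{FHK,FLD} state that the maximal deviation of a unitary eigenvalue counting function with $k$ particles is $\m(k)+\OP(1)$. For circular $\beta$-ensembles, tightness was proved by Chhaibi, Madaule and Najnudel \cite{CMN} and convergence in law by Paquette and Zeitouni \cite{PZ}; see also \cite{LNPZ}. The leading term is known for the Sine$_\beta$ process \cite{HP}, for unitary invariant Hermitian ensembles \cite{CFLW}, and for $\beta$-ensembles and Wigner matrices \cite{BLZ}. An upper bound at leading order for the Airy process is given in \cite{CC2}.

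All these results concern particles with continuous positions. The proofs with the sharpest precision use independent Verblunsky coefficients or Dyson Brownian motion, and neither tool applies to the lattice models below.

\paragraph{Main result for Plancherel partitions.}
Let $\lambda$ be a random partition of $n$ with law $(\dim\lambda)^2/n!$, and let
\begin{equation}\label{defN}
\cN(x)=\#\{i\ge1:\lambda_i-i+\tfrac12>x\},\qquad
\mu_L(x)=\frac1\pi\int_0^\pi(2L\cos\theta-x)_+\,d\theta .
\end{equation}
The profile $\omega_\lambda$ of the Young diagram in rotated coordinates equals $x+2\cN(x)$ at integers $x$ and is linear in between. Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK} discovered that it is uniformly within $o(\sqrt n)$ of
\[
\sqrt n\,\Omega(x/\sqrt n)=x+2\mu_{\sqrt n}(x),\qquad
\Omega(u)=\begin{cases}\frac2\pi\big(u\arcsin\frac u2+\sqrt{4-u^2}\big),&|u|\le2,\\ |u|,&|u|>2.\end{cases}
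\]
The difference is asymptotically Gaussian after integration against a polynomial, by Kerov's theorem \cite{IO}, and at a fixed bulk point after division by $\sqrt{\log n}$ \cite{BS}. We determine its size in the uniform norm.

\begin{theorem}\label{thm1}
Let $\sigma\in\{1,-1\}$. As $n\to\infty$,
\begin{equation}\label{main1}
\sup_{x\in\R}\ \sigma\Big(\omega_\lambda(x)-\sqrt n\,\Omega(x/\sqrt n)\Big)
=\frac1\pi\Big(\log n-\frac32\log\log n\Big)+\OP(1).
\end{equation}
More generally, the random variables
\begin{equation}\label{main2}
\sup_{x\ge x_*}\ \sigma\big(\cN(x)-\mu_{\sqrt n}(x)\big)-\m\big(\mu_{\sqrt n}(x_*)\big),
\end{equation}
indexed by all $n$ and all $x_*\ge0$ with $\mu_{\sqrt n}(x_*)\ge3$, form a tight family.
\end{theorem}

We are not aware of an earlier determination even of the leading constant in \eqref{main1}.

\begin{remark}
The second statement says that the first $k$ rows of $\lambda$ deviate from their classical locations by at most $\m(k)+\OP(1)$ local spacings, and that this bound is attained. The rescaled rows $n^{-1/6}(\lambda_i-2\sqrt n)$ converge to the Airy process \cite{BOO,J1}. Take $x_*=2\sqrt n-rn^{1/6}$ and let $n\to\infty$. As a by-product we obtain, for the counting function studied in \cite{CC1,CC2},
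\[
\sup_{x\ge-r}\sigma\Big(N_{(x,+\infty)}-\frac2{3\pi}(-x)_+^{3/2}\Big)=\frac3{2\pi}\log r-\frac3{4\pi}\log\log r+\OP(1),\qquad r\to+\infty .
\]
\end{remark}

\paragraph{Main result for general kernels.}
Let $X$ be a determinantal process on a translate of $\Z$, with a Hermitian kernel $0\le K\le1$. Let $W\subset\R$ be an interval of length $\ell$, and let $2W$ be the concentric interval of length $2\ell$. Fix constants $\delta>0$ and $\Lambda,\Lambda_2,\Lambda_3,\ldots\ge1$. A \emph{phase} of density $\varrho\in(0,1-\delta]$ is a smooth function $F$ on $2W$ such that
\begin{equation}\label{phase}
\Lambda^{-1}\varrho\le F'\le\min(\Lambda\varrho,1-\delta),\qquad |F^{(j)}|\le\Lambda_j\,\varrho\,\ell^{1-j}\quad(j\ge2).
\end{equation}
The density may be very small; this is what allows us to reach a soft edge. We compare $K$ with
\[
S_F(x,y)=\frac{\sin\pi(F(x)-F(y))}{\pi(x-y)},\qquad S_F(x,x)=F'(x),
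\]
both viewed as matrices indexed by the lattice points of $W$. For a matrix $A$, let $\varepsilon_r(A)$ be its trace norm distance to the matrices of rank at most $r$. In particular $\varepsilon_0(A)=\|A\|_1$. Write $\av_W$ for the Lebesgue average over $W$, and define
\[
h^W=g-\av_Wg,\qquad g(x)=\#\big(X\cap W\cap(-\infty,x]\big)-F(x).
\]

\begin{theorem}\label{thm2}
Suppose that $\|K-S_F\|_1\le\Lambda$, and let $\sigma\in\{1,-1\}$.
\begin{enumerate}
\item[(a)] As $\varrho\ell\to\infty$, we have $\ \sup_W\sigma h^W=\m(\varrho\ell)+\OP(1)$.
\item[(b)] If moreover $\varepsilon_r(K-S_F)\le\Lambda/(1+r)$ for all $r\ge0$, then for $t\ge1$ and $\varrho\ell\ge3$,
\[
\PP\Big(\sup_W\sigma h^W>\m(\varrho\ell)+t\Big)\le C\Big(\frac1{t^2}+\frac1{\varrho\ell}\Big).
\]
\end{enumerate}
The tightness in (a) and the constant in (b) depend only on $\delta$, $\Lambda$ and the $\Lambda_j$.
\end{theorem}

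\begin{remark}
The discrete sine process of density $\varrho\in(0,1)$ has $K=S_F$ with $F(x)=\varrho x$. Its largest discrepancy over subintervals $I$ of $[0,\ell]$ is therefore
\[
\sup_{I}\big|\#(X\cap I)-\varrho|I|\big|=2\m(\ell)+\OP(1).
\]
This process describes the lozenges of one type along a lattice line in the translation invariant liquid lozenge tilings of the plane \cite{OR}. The formula thus gives the oscillation of their centered height function along a segment.
\end{remark}

\paragraph{Main result for the Aztec diamond.}
The $p$-th row of a uniformly random domino tiling of the Aztec diamond of order $M$ is encoded by $p$ particles in $\{0,\ldots,M\}$. Their law is proportional to $\prod_{i<j}(x_i-x_j)^2\prod_j\binom M{x_j}$, and the height function along the row is an affine function of their counting function \cite{J2}. Let $\cN_{\rm Az}(x)$ be the number of particles in $[0,x]$.

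\begin{theorem}\label{thm3}
Let $M\to\infty$ and $p/M\to\tau$. Let $U$ be a compact interval of positive length on which $(u-\frac12)^2+(\tau-\frac12)^2<\frac14$. Then, for $\sigma\in\{1,-1\}$,
\[
\sup_{x\in MU}\sigma\big(\cN_{\rm Az}(x)-\E\,\cN_{\rm Az}(x)\big)=\m(M)+\OP(1).
\]
\end{theorem}

\begin{remark}
We do not prove that the $\OP(1)$ terms converge in law. Our results on tilings concern lines, and not the maximum over a two-dimensional region.
\end{remark}

\paragraph{Outline.}
We compare lattice processes with the circular unitary ensemble (CUE). Section \ref{sec2} shows that kernels at bounded trace distance give processes which differ by a bounded number of points. This reduces Theorem \ref{thm2} to a model process on a discrete circle, which we study in Section \ref{sec3}.

After every point is moved by an independent band-limited noise, the model process and a reparametrized CUE have almost the same law. For constant density, this is a form of the band-limited mimicry found by Lagarias and Rodgers \cite{LR} and by Tao \cite{Tao}. The difficulty is to remove the noise without losing more than $O(1)$ in the maximum. We do this by passing to low temperature partition functions, which are stable under the noise by Jensen's inequality and a coupling with the Palm measure.

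Theorem \ref{thm2} is proved in Section \ref{sec4}, Theorem \ref{thm1} in Section \ref{sec5}, and Theorem \ref{thm3} in Section \ref{sec6}. The appendix contains the estimates for the CUE. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Couplings of determinantal processes}\label{sec2}

We use Lyons' domination theorem \cite[Theorem 6.2]{Ly}: if $H_0\subset H_1$ are subspaces of $\ell^2$ of a finite set, the determinantal processes of the two orthogonal projections can be coupled so that the first is contained in the second.

\begin{lemma}\label{coupling}
Let $K,K'$ be Hermitian matrices on a finite set $E$, with spectra in $[0,1]$. For every integer $r\ge1$, their determinantal processes $X,X'$ can be coupled so that
\[
\PP(|X\triangle X'|>5r)\le2\varepsilon_r(K-K')/r .
\]
\end{lemma}

\begin{proof}
\emph{Ordered kernels.} Suppose that $K\le K'$. Write
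\[
K=V_0^*V_0,\qquad K'-K=V_1^*V_1,\qquad 1-K'=V_2^*V_2,
\]
where $V_1$ has $\operatorname{rank}(K'-K)$ rows. Stacking $V_0,V_1,V_2$ gives an isometry, which we complete to a unitary matrix by adding columns. The conjugated rows of its first block, and those of its first two blocks, span nested subspaces. The projections onto these subspaces compress to $K$ and $K'$ on $E$. Lyons' theorem therefore gives a coupling with
\[
X\subset X',\qquad |X'\setminus X|\le\operatorname{rank}(K'-K),\qquad \E|X'\setminus X|=\operatorname{Tr}(K'-K).
\]

\emph{Trace norm.} In general there is a coupling with $\E|X\triangle X'|\le\|K-K'\|_1$. By continuity we may assume that both spectra lie in $(0,1)$. Decompose $K'-K=A_+-A_-$ into positive and negative parts, and go from $K$ to $K'$ by alternately adding $A_+/q$ and subtracting $A_-/q$. For large $q$, all intermediate spectra lie in $[0,1]$, and we can compose the ordered couplings.

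\emph{Finite rank.} If $\operatorname{rank}(K-K')\le r$, there is a coupling with $|X\triangle X'|\le2r$. To see this, let $\Pi$ be the projection onto $K^{1/2}\ker(K-K')$, and put $K_0=K^{1/2}\Pi K^{1/2}$. Then $0\le K_0\le K$. The difference $K-K_0$ vanishes on $\ker(K-K')$, so it has rank at most $r$. Moreover
\[
\langle f,K_0f\rangle=\sup_{w\in\ker(K-K')}\big(2\Re\langle f,Kw\rangle-\langle w,Kw\rangle\big),
\]
so $K'$ gives rise to the same matrix $K_0$. We apply the ordered coupling twice.

\emph{Conclusion.} Let $\varepsilon=\varepsilon_r(K-K')$. Choose a Hermitian $A$ with $\operatorname{rank}(A-K)\le r$ and $\|A-K'\|_1=\varepsilon$. At most $r$ eigenvalues of $A$ lie outside $[0,1]$. By Mirsky's inequality, their distances to $[0,1]$ add up to at most $\varepsilon$. Moving them to the nearest endpoint gives a matrix $0\le K''\le1$ with
\[
\operatorname{rank}(K''-K)\le2r,\qquad \|K''-K'\|_1\le2\varepsilon .
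\]
We can thus arrange that $|X\triangle X''|\le4r$ and $\E|X''\triangle X'|\le2\varepsilon$. Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{smooth}
Let $W,W'$ be intervals of length $\ell\ge1$. Suppose that $|\partial_y^jk(x,y)|\le C_0\ell^{-1-j}$ on $W\times2W'$ for $0\le j\le3$, and that $|f|,|g|\le1$. Then the matrix $A=(f(x)k(x,y)g(y))$, indexed by the lattice points of $W\times W'$, satisfies $\varepsilon_r(A)\le CC_0/(1+r)$.
\end{lemma}

\begin{proof}
Multiply $k$ by a smooth cutoff in $y$, equal to $1$ on $W'$ and supported in $2W'$, and expand in a Fourier series on $2W'$. The $j$-th term contributes a matrix of rank at most one and trace norm at most $CC_0(1+|j|)^{-3}$.
\end{proof}

We also recall that a determinantal process with a projection kernel satisfies
\begin{equation}\label{var}
\operatorname{Var}\sum_{x\in X}f(x)=\frac12\sum_{x,y}(f(x)-f(y))^2|K(x,y)|^2 .
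\end{equation}

\section{Analysis of a model process on the discrete circle}\label{sec3}

Let $P$ and $N$ be large integers, with $N$ odd. Let $F:\R\to\R$ satisfy $F(x+P)=F(x)+N$, and suppose that \eqref{phase} holds on $\R$ with $\ell=P$ and $\varrho=N/P$. Put $\T=\R/P\Z$, and let $\mathbb L\subset\T$ be the image of a translate of $\Z$. Constants in this section depend only on those in \eqref{phase}. The notation $O(P^{-\infty})$ means $O(P^{-D})$ for every $D$.

For a configuration $Y$ of $N$ points in $\T$, an arc $I\subset\T$ and $s\in\R$, define
\[
h_Y(x)=\sum_{y\in Y}b\Big(\frac{F(x)-F(y)}N\Big),\qquad b(t)=\tfrac12-t+\lfloor t\rfloor,\qquad
Z_s(Y,I)=\int_Ie^{sh_Y}\,dF .
\]
Thus $h_Y$ is the counting function of $Y$ minus $F$, up to an additive constant. We only use $s\in\{\pm4\pi,\pm8\pi\}$. Since $h_Y+F$ is nondecreasing, we have
\begin{equation}\label{maxZ}
Z_s(Y,I)\ge c\,\exp\Big(\sup_{I'}sh_Y\Big)
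\end{equation}
whenever $F(I)$ contains the $1$-neighborhood of $F(I')$.

\subsection{Construction}
The functions
\[
e_k(x)=(F'(x)/N)^{1/2}e^{2\pi ikF(x)/N},\qquad |k|\le(N-1)/2,
\]
are orthonormal in $L^2(\T)$. Let $X^\circ$ be the $N$-point process on $\T$ with density $|\det e_k(x_j)|^2/N!$. Then $F(X^\circ)$ is the CUE on $\R/N\Z$. The process $X^\circ$ has intensity $F'\le1$ and kernel
\begin{equation}\label{Kcirc}
K^\circ(x,y)=\sqrt{F'(x)F'(y)}\ \frac{\sin\pi(F(x)-F(y))}{N\sin\big(\pi(F(x)-F(y))/N\big)} .
\end{equation}

We say that $e^{2\pi i\xi x}$ has frequency $\xi$. The local frequency $kF'/N$ of $e_k$ is at most $(1-\delta)/2$ in modulus. After the substitution $x=Pu$, repeated integration by parts shows that the Fourier coefficient of $e_k$ at frequency $j/P$ is $O(|j|^{-\infty})$ when $|j|/P>\frac12-\frac\delta4$. Delete these coefficients and orthonormalize the resulting functions. We obtain orthonormal trigonometric polynomials $\hat e_k$, with frequencies at most $\frac12-\frac\delta4$ in modulus, such that $\hat e_k=e_k+O(P^{-\infty})$ uniformly.

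For a trigonometric polynomial $g$ on $\T$ with all frequencies in $(-1,1)$, we have
\begin{equation}\label{quad}
\sum_{x\in\mathbb L}g(x)=\int_\T g(x)\,dx .
\end{equation}
Hence the $\hat e_k$ are also orthonormal in $\ell^2(\mathbb L)$. The \emph{model process} $X^\bullet$ is the $N$-point process on $\mathbb L$ with weights $|\det\hat e_k(x_j)|^2/N!$. Its kernel is a projection and satisfies
\begin{equation}\label{Kbullet}
K^\bullet(x,y)=K^\circ(x,y)+O(P^{-\infty}).
\end{equation}

\subsection{Adding and removing noise}
Fix an even probability density $\psi$ in the Schwartz class whose frequencies lie in $(-\delta/2,\delta/2)$. Let $\psi_P$ be its $P$-periodization, and let $\xi$ have density $\psi_P$ on $(-P/2,P/2]$. Then $\Psi(u)=\PP(|\xi|\ge u)$ decays faster than any power of $u$, uniformly in $P$. For a configuration $Y$, let
\[
\widetilde Y=\{y+\xi_y:y\in Y\},
\]
where the $\xi_y$ are independent copies of $\xi$.

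\begin{lemma}\label{mimic}
The total variation distance between $\widetilde X^\bullet$ and $\widetilde X^\circ$ is $O(P^{-\infty})$.
\end{lemma}

\begin{proof}
The density of $\widetilde X^\bullet$ at $(z_1,\ldots,z_N)$ is
\[
\frac1{N!}\sum_{x\in\mathbb L^N}|\det\hat e_k(x_j)|^2\prod_j\psi_P(z_j-x_j).
\]
In each $x_j$, the summand has its frequencies in $(-1,1)$. By \eqref{quad}, the sum equals the integral over $\T^N$. It remains to replace $\hat e_k$ by $e_k$. The two normalized determinants differ in $L^2(\T^N)$ by at most $\sum_k\|\hat e_k-e_k\|_2=O(P^{-\infty})$.
\end{proof}

Next we compare $h_Y$ with $h_{\widetilde Y}$. Lift $Y$ to a periodic subset $Y^{\rm per}$ of $\R$, using the same displacement for all copies of a point. The definition of $b$ gives $h_{\widetilde Y}=h_Y+\varphi+\Delta$, where
\[
\varphi(x)=\sum_{y\in Y^{\rm per}}\big(\one_{y+\xi_y\le x}-\one_{y\le x}\big),\qquad
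\Delta=\frac1N\sum_{y\in Y}\big(F(y+\xi_y)-F(y)\big).
\]
Since $F'\le1$, we have $\E[\Delta^2\mid Y]\le C$. For almost every $x$, only the copy of a point which is nearest to $x$ can contribute to $\varphi(x)$. The contributing terms are therefore independent given $Y$.

\begin{lemma}\label{noise}
Let $Y$ be $X^\bullet$ or $X^\circ$, and let $I$ be an arc or the whole circle. Then
\begin{align}
\E\big[e^{-s\Delta}Z_s(\widetilde Y,I)\mid Y\big]&\le C\int_{-P/2}^{P/2}\psi_P(u)\,Z_s(Y,I-u)\,du,\label{up}\\
Z_s(\widetilde Y,I)&\ge e^{-|s|(|\Delta|+\Theta)}Z_s(Y,I),\label{down}
\end{align}
where $\Theta\ge0$ and $\E\Theta\le C$. If $Y=X^\bullet$, then $\E[\Theta\mid Y]\le C$.
\end{lemma}

\begin{proof}
The function
\[
G(u)=s^{-1}\log\big(1+(e^s-1)\PP(\xi\le u)\big)
\]
is the distribution function of a probability measure on $[-P/2,P/2]$, whose density is at most $C\psi_P$. By independence,
\begin{align*}
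s^{-1}\log\E[e^{s\varphi(x)}\mid Y]&=\sum_{y\in Y^{\rm per}}\big(G(x-y)-\one_{y\le x}\big)\\
&=\int\big(h_Y(x-u)-h_Y(x)+F(x-u)-F(x)\big)\,dG(u).
\end{align*}
The terms containing $F$ contribute $O(1)$. By Jensen's inequality,
\[
\E[e^{s(h_Y(x)+\varphi(x))}\mid Y]\le C\int e^{sh_Y(x-u)}\psi_P(u)\,du .
\]
We integrate over $I$ and use $F'(x)\le\Lambda^2F'(x-u)$ to obtain \eqref{up}.

Now let $\pi_Y$ be the probability measure $e^{sh_Y}dF/Z_s(Y,I)$ on $I$. Jensen's inequality gives \eqref{down} with $\Theta=\int|\varphi|\,d\pi_Y$. We have
\begin{equation}\label{theta}
\E[\Theta\mid Y]\le\int\sum_{y\in Y}\Psi(\operatorname{dist}(x,y))\,\pi_Y(dx).
\end{equation}
For a subset of the lattice, the sum is bounded by a constant.

For $Y=X^\circ$, let $\E^y$ denote the Palm expectation given a point at $y$. The expectation of the right side of \eqref{theta} is
\[
\int_I\int_\T\Psi(\operatorname{dist}(x,y))\ \E^y\Big[\frac{e^{sh_Y(x)}}{Z_s(Y,I)}\Big]F'(y)\,dy\,dF(x).
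\]
The reduced Palm version of a projection determinantal process can be obtained from the process by deleting one point \cite{MO}. Hence the Palm configuration is obtained by moving one point to $y$. This changes $h_Y$ by a function of oscillation at most $1$. The Palm expectation above is therefore at most $e^{|s|}$ times the ordinary expectation. The integral in $y$ is now bounded by a constant, and the remaining integral is $\E\,\pi_Y(I)=1$.
\end{proof}

\subsection{Extreme values}

\begin{proposition}\label{model}
Let $\sigma\in\{1,-1\}$ and $h=h_{X^\bullet}$.
\begin{enumerate}
\item[(a)] For $t\ge1$, we have $\PP(\sup_\T\sigma h>\m(N)+t)\le C(t^{-2}+P^{-1})$.
\item[(b)] There are constants $p_0,t_0>0$ such that $\PP(\sup_W\sigma h\ge\m(N)-t_0)\ge p_0$ for all large $N$ and every arc $W$ of length at least $P/5$.
\item[(c)] For every arc $I$, we have $\E(\av_Ih)^2\le C(P/|I|)^2$.
\end{enumerate}
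\end{proposition}

\begin{proof}
Write $\m=\m(N)$.

(a) Let $s=4\pi\sigma$. Given $X^\bullet$, we have $|\Delta|+\Theta\le C_0$ with probability at least $\frac12$, for a suitable constant $C_0$. By \eqref{down} and Lemma \ref{mimic},
\[
\PP\big(Z_s(X^\bullet,\T)>e^{4\pi(\m+t)}\big)\le2\,\PP\big(Z_s(\widetilde X^\circ,\T)>e^{4\pi(\m+t-C_0)}\big)+CP^{-1}.
\]
The event on the right implies one of the following three events for $X^\circ$:
\[
|\Delta|>\frac t4,\qquad Z_s(X^\circ,\T)>e^{4\pi(\m+t/4)},\qquad
\frac{e^{-s\Delta}Z_s(\widetilde X^\circ,\T)}{Z_s(X^\circ,\T)}>e^{4\pi(t/2-C_0)} .
\]
The first has probability at most $Ct^{-2}$. The other two have probability at most $Ce^{-ct}$, by Proposition \ref{cue} and by \eqref{up} respectively. Hence
\begin{equation}\label{Zlat}
\PP\big(Z_{4\pi\sigma}(X^\bullet,\T)>e^{4\pi(\m+t)}\big)\le C(t^{-2}+P^{-1}),
\end{equation}
and (a) follows from \eqref{maxZ}.

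(b) Let $I$ be the middle third of $W$, and let $I'$ be the middle third of $I$. A bounded number of rotations of $F(I')$ cover $\R/N\Z$. By \eqref{CMN} and rotation invariance of the CUE, we have $\sup_{I'}\sigma h_{X^\circ}\ge\m-C$ with probability at least some constant $p_1>0$.

Take $s=8\pi\sigma$. We apply \eqref{maxZ}, then \eqref{down} for $X^\circ$, then Lemma \ref{mimic}. For a large enough constant $C$, this gives
\[
Z_s(\widetilde X^\bullet,I)\ge e^{8\pi(\m-C)}
\]
with probability at least $3p_1/4$. On the other hand, $I-u\subset W$ for $|u|\le P/15$, so \eqref{up} gives
\[
Z_s(\widetilde X^\bullet,I)\le\OP(1)\big(Z_s(X^\bullet,W)+P^{-2}Z_s(X^\bullet,\T)\big).
\]
By (a), we have $Z_s(X^\bullet,\T)\le Pe^{8\pi\m}\OP(1)$, so the last term is negligible. Therefore $Z_s(X^\bullet,W)\ge e^{8\pi(\m-C)}$ with probability at least $p_1/2$, after increasing $C$. Finally,
\[
Z_{8\pi\sigma}(X^\bullet,W)\le e^{4\pi\sup_W\sigma h}\,Z_{4\pi\sigma}(X^\bullet,\T).
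\]
Together with \eqref{Zlat}, this proves (b) with $p_0=p_1/4$.

(c) We have $\av_Ih=\sum_{y\in X^\bullet}f(y)$, where $f$ is periodic and $C/|I|$-Lipschitz, $|f|\le\frac12$, and $\int_\T f\,dF=0$. By \eqref{Kbullet}, the mean is $\sum_{y\in\mathbb L}f(y)F'(y)+O(1)$. Comparing the sum with the integral shows that this is $O(P/|I|)$. By \eqref{Kcirc} and \eqref{Kbullet}, we have $|K^\bullet(x,y)|\le C/\operatorname{dist}(x,y)$. So \eqref{var} bounds the variance by $C(P/|I|)^2$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

We may assume that $\varrho\ell$ is large.

\paragraph{Comparison with the model process.}
Let $P=\lceil4\ell\rceil$. Let $\chi$ be a smooth cutoff on scale $\ell$, equal to $1$ on $W$ and supported in $2W$. On a period containing $2W$, replace $F'$ by $\chi F'+(1-\chi)\varrho'$. We choose $\varrho'\in[\varrho/2,\varrho]$ so that the integral $N$ of this function is an odd integer. This extends $F|_W$ to a function as in Section \ref{sec3}, with $N\asymp\varrho\ell$. In particular $\m(N)=\m(\varrho\ell)+O(1)$.

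For the extended function, \eqref{Kcirc} gives
\[
K^\circ(x,y)-S_F(x,y)=\sin\pi(F(x)-F(y))\ k(x,y),
\]
where
\[
k(x,y)=\frac{\sqrt{F'(x)F'(y)}}{N\sin(\pi(F(x)-F(y))/N)}-\frac1{\pi(x-y)} .
\]
The singularities on the diagonal cancel, and $u\mapsto F(Pu)/N$ is a circle diffeomorphism with uniform bounds. Hence $k$ satisfies the hypothesis of Lemma \ref{smooth} on $W\times2W$. The sine is a difference of two products of bounded functions. With \eqref{Kbullet}, we conclude that
\[
\varepsilon_r(K^\bullet-S_F)\le C/(1+r).
\]
Now $\varepsilon_{2r}(A+B)\le\varepsilon_r(A)+\varepsilon_r(B)$. By Lemma \ref{coupling}, for each $r\ge1$ we can couple $X\cap W$ and $X^\bullet\cap W$ so that they differ by at most $10r$ points, except with probability $C/r$. Under the hypothesis of (b), the exceptional probability is $C/r^2$.

Adding a point changes $h^W$ by at most $1$ in the uniform norm. For the model process, $h^W=h_{X^\bullet}-\av_Wh_{X^\bullet}$. Proposition \ref{model} therefore yields part (b) and the upper bound in part (a). It also yields the two statements
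\begin{gather}
\PP\Big(\sup_W\sigma h^W\ge\m(\varrho\ell)-t_1\Big)\ge p_0/2,\label{positive}\\
\av_Ih^W=\OP(1)\quad\text{for subintervals $I\subset W$ with $\ell/|I|$ bounded.}\label{anchors}
\end{gather}
Here $t_1$ and $p_0$ depend only on $\delta$, $\Lambda$ and the $\Lambda_j$.

\paragraph{The lower bound.}
Fix an integer $q$. Divide $W$ into $q$ equal intervals, and let $W_1,\ldots,W_q$ be their middle quarters. Each $W_i$ satisfies the hypotheses of the theorem with the same constants. So \eqref{positive} holds for each $W_i$, with $\ell/4q$ in place of $\ell$, and with $p_0$ and $t_1$ independent of $q$.

For $i\ne j$, the block of $S_F$ indexed by $W_i\times W_j$ has bounded trace norm, by Lemma \ref{smooth}. Hence the restriction of $K$ to $\bigcup_iW_i$ is within $Cq^2$, in trace norm, of the direct sum of its restrictions to the $W_i$. The direct sum describes $q$ independent processes. By Lemma \ref{coupling},
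\[
\PP\Big(\max_i\sup_{W_i}\sigma h^{W_i}<\m(\varrho\ell/4q)-t_1-5r\Big)\le(1-p_0/2)^q+Cq^2/r
\]
for all $r\ge1$, once $\varrho\ell/q$ is large. The right side is arbitrarily small if we choose first $q$ and then $r$ large. On $W_i$ we have $h^W=h^{W_i}+\av_{W_i}h^W$, and the last term is tight by \eqref{anchors}. Since $\m(\varrho\ell/4q)=\m(\varrho\ell)+O(1)$ for fixed $q$, the lower bound in (a) follows. \qed

\section{Asymptotic analysis of the discrete Bessel kernel}\label{sec5}

\subsection{A criterion for integrable kernels}

\begin{lemma}\label{integrable}
Let $F$ be a phase on $2W$. Let $A,B$ be holomorphic in the disk of radius $2\ell$ concentric with $W$, with $\sup|A|\cdot\sup|B|\le C_0$. On $2W$, put $f=e^{-i\pi F}A$ and $g=e^{-i\pi F}B$, and suppose that $\Im(f\bar g)=1/\pi$. Define
\[
K(x,y)=\frac{\Re f(x)\Re g(y)-\Re g(x)\Re f(y)}{x-y},
\]
extended by continuity to the diagonal. Then $\varepsilon_r(K-S_F)\le CC_0/(1+r)$.
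\end{lemma}

\begin{proof}
Write $A^*(z)=\overline{A(\bar z)}$, and likewise for $B$. The numerator of $K$ equals
\[
\Re\big[e^{-i\pi(F(x)-F(y))}P_1(x,y)+e^{-i\pi(F(x)+F(y))}P_2(x,y)\big],
\]
where
\[
P_1=\tfrac12\big(A(x)B^*(y)-B(x)A^*(y)\big),\qquad P_2=\tfrac12\big(A(x)B(y)-B(x)A(y)\big).
\]
We have $P_1(x,x)=i/\pi$ and $P_2(x,x)=0$. Replacing $(P_1,P_2)$ by $(i/\pi,0)$ turns $K$ into $S_F$. The functions $(P_1-i/\pi)/(x-y)$ and $P_2/(x-y)$ are holomorphic, and they are $O(C_0/\ell)$ on the bidisk of radius $3\ell/2$. Cauchy's estimates and Lemma \ref{smooth} finish the proof.
\end{proof}

\subsection{The kernel in a window}
Suppose that $|\lambda|$ is Poisson with mean $L^2$, and that $\lambda$ has the Plancherel law given its size. We write $\cN_L$ for the counting function \eqref{defN} in this case. By \cite{BOO,J1}, the points $\lambda_i-i+\frac12$ form a determinantal process on $\Z+\frac12$ with the projection kernel
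\begin{equation}\label{bessel}
K_L(x,y)=\sum_{j=\frac12,\frac32,\ldots}J_{x+j}J_{y+j}=L\,\frac{J_{x-1/2}J_{y+1/2}-J_{x+1/2}J_{y-1/2}}{x-y},\qquad J_\nu=J_\nu(2L).
\end{equation}
The diagonal values of the last expression are obtained by continuity in the order. Write $\mu=\mu_L$. For $x=2L\cos\vartheta$, we have
\[
\pi\mu(x)=2L(\sin\vartheta-\vartheta\cos\vartheta),\qquad \mu'(x)=-\vartheta/\pi .
\]

Given $x_0=2L\cos\vartheta_0\in[0,2L)$, put
\[
\kappa=2L-x_0\asymp L\vartheta_0^2,\qquad \ell=c_0\kappa,\qquad \varrho=\vartheta_0/\pi,
\]
where $c_0$ is a small absolute constant. Let $W(x_0)$ be the interval of length $\ell$ centered at $x_0$. Then
\[
\varrho\ell\asymp\kappa^{3/2}L^{-1/2}\asymp\mu(x_0).
\]
We assume that $\varrho\ell$ is large, so that $\kappa\ge L^{1/3}$. The function $F=-\mu$ is holomorphic in the disk $|z-x_0|\le4\ell$, where $|F'-\varrho|\le\varrho/4$. By Cauchy's estimates, it is a phase with absolute constants.

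\begin{lemma}\label{window}
On $W(x_0)$, we have $\varepsilon_r(K_L-S_F)\le C/(1+r)$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $H_\nu=H^{(1)}_\nu(2L)$, so that $J_\nu=\Re H_\nu$ for real $\nu$. We first prove a Debye type bound:
\begin{equation}\label{debye}
|a(\nu)|\le C(L\vartheta_0)^{-1/2}\quad\text{for }|\nu-x_0|\le4\ell,\qquad\text{where } a(\nu)=e^{-i\pi\mu(\nu)}H_\nu .
\end{equation}
Write $\nu=2L\cos\vartheta$, so that $|\vartheta-\vartheta_0|\le Cc_0\vartheta_0$. We start from \cite[\S10.9]{NIST}
\[
H_\nu=\frac1{\pi i}\int_{-\infty}^{\infty+\pi i}e^{2L\sinh w-\nu w}\,dw,
\]
and substitute $w=i\vartheta+u$. This gives
\[
a(\nu)=\frac1{\pi i}\int e^{2L\phi_\vartheta(u)}du,\qquad \phi_\vartheta(u)=i\sin\vartheta\,(\cosh u-1)+\cos\vartheta\,(\sinh u-u).
\]
We integrate along $u=p+iq$, $p\in\R$, where
\[
q=-\min(|p|,\vartheta_0)\ \text{ for }p\le0,\qquad q=\min(A_0p,\pi-\vartheta_0)\ \text{ for }p\ge0,
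\]
and $A_0$ is a large absolute constant. Then
\[
\Re\phi_{\vartheta_0}=\sinh p\,\cos(\vartheta_0+q)-p\cos\vartheta_0 .
\]
On the four pieces of the contour, taken from left to right, this is at most
\[
-(\sinh|p|-|p|),\qquad -c\vartheta_0p^2,\qquad p^3-cA_0p^2(\vartheta_0+A_0p),\qquad-\sinh p .
\]
In all cases $\Re\phi_{\vartheta_0}\le-c\vartheta_0(\cosh p-1)$. On the contour we also have $|\phi_\vartheta-\phi_{\vartheta_0}|\le C|\vartheta-\vartheta_0|(\cosh p-1)$. For small $c_0$, we obtain
\[
|a(\nu)|\le C\int_\R e^{-cL\vartheta_0(\cosh p-1)}dp,
\]
which proves \eqref{debye}.

Now take $f(x)=LH_{x-1/2}$ and $g(x)=H_{x+1/2}-H_{x-1/2}$ in Lemma \ref{integrable}. The resulting kernel is $K_L$. The identity $J_{\nu+1}(z)Y_\nu(z)-J_\nu(z)Y_{\nu+1}(z)=2/(\pi z)$ \cite[\S10.5]{NIST} gives $\Im(f\bar g)=1/\pi$. By \eqref{debye}, we have $|A|\le CL(L\vartheta_0)^{-1/2}$. Next, $\partial_\nu H_\nu=e^{i\pi\mu}(i\pi\mu'a+a')$, with $|\mu'|\le C\vartheta_0$ and $1/\ell\le C\vartheta_0$. Cauchy's estimate for $a'$ then gives $|B|\le C\vartheta_0(L\vartheta_0)^{-1/2}$. Hence $\sup|A|\cdot\sup|B|\le C$.
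\end{proof}

\subsection{Mean and variance}
Theorem \ref{thm2} controls $\cN_L-\mu$ only after subtraction of its average over a window. The next lemma bounds this average.

\begin{lemma}\label{anchor}
For $L\ge1$ and all $x$, we have $|\E\cN_L(x)-\mu(x)|\le C$. Moreover,
\[
\E\big(\av_{W(x_0)}(\cN_L-\mu)\big)^2\le C .
\]
\end{lemma}

\begin{proof}
Since $\sum_{\nu\in\Z}J_\nu w^\nu=e^{L(w-1/w)}$, Parseval's identity gives
\begin{equation}\label{gf}
\sum_{\nu\in\Z}J_\nu^2e^{z\nu}=\frac1{2\pi}\int_{-\pi}^\pi e^{4L\sinh(z/2)\cos\theta}\,d\theta .
\end{equation}
Let $\zeta$ take the value $\nu\in\Z$ with probability $J_\nu^2$, and let $\zeta'=2L\cos\theta$ with $\theta$ uniform. Both variables are centered. Their characteristic functions are $J_0(4L\sin(t/2))$ and $J_0(2Lt)$. For integer $x$, the series in \eqref{bessel} gives $\E\cN_L(x)=\E(\zeta-x)_+$, while $\mu(x)=\E(\zeta'-x)_+$. We use $|u|=\frac1\pi\int_\R(1-\cos tu)t^{-2}dt$ and $|J_0(u)|+|J_0'(u)|\le C|u|^{-1/2}$ to obtain
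\begin{align*}
|\E\cN_L(x)-\mu(x)|&\le\int_0^\infty\frac{|J_0(4L\sin(t/2))-J_0(2Lt)|}{t^2}\,dt\\
&\le C+C\int_0^1\frac{\min(1,Lt^3)}{t^2\sqrt{Lt}}\,dt\le C .
\end{align*}
The bound extends to real $x$, because $\cN_L$ is monotone and $\mu$ is $1$-Lipschitz.

For the variance, we claim that for all $\kappa'\ge L^{1/3}$,
\begin{equation}\label{L2}
\sum_{\nu\ge2L-\kappa'}J_\nu^2\le C(\kappa'/L)^{1/2},\qquad
\sum_{\nu\ge2L-\kappa'}(J_{\nu+1}-J_\nu)^2\le C(\kappa'/L)^{3/2}.
\end{equation}
This is trivial for $\kappa'\ge L$. Otherwise take $z=1/\kappa'$ in \eqref{gf}. The integrand is at most $Ce^{2Lz}e^{-cLz\theta^2}$, which gives the first bound. For the second, Parseval's identity contains the additional factor $|e^{-z/2-i\theta}-1|^2\le C(z^2+\theta^2)$, and $z^2\le1/(Lz)$.

Now $\av_{W(x_0)}\cN_L$ is the linear statistic of a function $f$ which vanishes for $x\le2L-2\kappa$ and satisfies $|f(x)-f(y)|\le C\min(1,|x-y|/\kappa)$. The numerator in \eqref{bessel} can be written as
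\[
(x-y)K_L(x,y)=L\big(J_{x-1/2}(J_{y+1/2}-J_{y-1/2})-(J_{x+1/2}-J_{x-1/2})J_{y-1/2}\big).
\]
By \eqref{L2}, the sum of its squares over $x\ge2L-2\kappa$ and $y\ge2L-2^j\kappa$ is at most $C2^{3j/2}\kappa^2$, for $j\ge1$. We split the sum in \eqref{var} dyadically according to the size of $(2L-y)/\kappa$. The variance is then at most
\[
C\sum_{j\ge1}\frac{2^{3j/2}\kappa^2}{(2^j\kappa)^2}\le C.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\paragraph{The Poissonized statement.}
Let $h_L=\cN_L-\mu_L$, let $x_*\ge0$, and suppose that $k=\mu_L(x_*)\ge3$. We show that
\[
\sup_{x\ge x_*}\sigma h_L(x)-\m(k)
\]
is tight, uniformly in $L$ and $x_*$. On a window $W=W(x_0)$, we have $h_L=-h^W+\av_Wh_L$.

For the lower bound, take $x_0$ to be the midpoint of $[x_*,2L]$. Then $W(x_0)\subset[x_*,2L]$ and $\varrho\ell\asymp k$. If $k$ is large, we apply Theorem \ref{thm2}(a) and Lemmas \ref{window} and \ref{anchor}. For bounded $k$, it suffices to note that the supremum is nonnegative.

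For the upper bound, let $t$ be large. Define
\[
x_j=2L-(2L-x_*)(1-c_0/2)^j,\qquad j\ge0,
\]
and let $k_j$ be the value of $\varrho\ell$ for $W(x_j)$. Then $k_j\asymp k(1-c_0/2)^{3j/2}$. Let $j_*$ be the first index with $k_j<\sqrt t$. The windows with $j<j_*$ cover $[x_*,x_{j_*})$. Since $d\m(k)/d\log k\ge c$ for $k\ge3$, these windows satisfy
\[
\m(k)-\m(k_j)\ge cj-C .
\]
Theorem \ref{thm2}(b) and Lemmas \ref{window} and \ref{anchor} give
\[
\PP\Big(\sup_{[x_*,x_{j_*})}\sigma h_L>\m(k)+t\Big)\le C\sum_{j<j_*}\Big(\frac1{(t+j)^2}+\frac1{k_j}\Big)\le\frac C{\sqrt t}.
\]
For $x\ge x_{j_*}$, we have $|h_L(x)|\le\cN_L(x_{j_*})+\mu_L(x_{j_*})$. The mean of the right side is at most $C\sqrt t$, by Lemma \ref{anchor}. So it exceeds $t$ with probability at most $C/\sqrt t$. This proves the claim.

\paragraph{De-Poissonization.}
Apply the Robinson--Schensted algorithm to the initial segments of one sequence of independent uniform variables. This couples the Plancherel partitions of all sizes so that they increase with the size. The function $\cN$ increases with the partition.

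Fix $A\ge1$, put $L_\pm^2=n\pm A\sqrt n$, and let $k=\mu_{\sqrt n}(x_*)$. Suppose first that $k\ge2A+6$, which forces $L_-^2>0$. By Chebyshev's inequality for the two Poisson sizes, we have $\cN_{L_-}\le\cN\le\cN_{L_+}$ with probability at least $1-3/A$. Also $0\le\partial_L\mu_L\le2/\pi$ and $|L_\pm-\sqrt n|\le A$. On the same event, therefore,
\[
h_{L_-}-A\le\cN-\mu_{\sqrt n}\le h_{L_+}+A .
\]
Moreover $\m(\mu_{L_\pm}(x_*))=\m(k)+O(1)$. The Poissonized statement now bounds \eqref{main2} from both sides.

If $k<2A+6$, the supremum in \eqref{main2} lies between $0$ and $\cN_{L_+}(x_*)+k$ with probability at least $1-3/A$. The latter variable has mean $O(A)$. Since $A$ is arbitrary, the family \eqref{main2} is tight.

Finally, take $x_*=0$, so that $k=2\sqrt n/\pi$. Then
\[
2\m(k)=\frac1\pi\Big(\log n-\frac32\log\log n\Big)+O(1).
\]
Since $|\omega_\lambda(x)-x-2\cN(x)|\le1$, this gives \eqref{main1} with the supremum restricted to $x\ge0$. Transposition of $\lambda$ preserves the Plancherel measure and reflects the profile, so the same holds for $x\le0$. \qed

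\section{Asymptotic analysis of the Krawtchouk kernel}\label{sec6}

We now prove Theorem \ref{thm3}. Let $w(x)=2^{-M}\binom Mx$ for real $x\in[0,M]$, and define the Krawtchouk polynomials by
\[
(1-z)^x(1+z)^{M-x}=\sum_{k\ge0}\cK_k(x)z^k .
\]
They are orthogonal for the weight $w$ on $\{0,\ldots,M\}$, with squared norms $\binom Mk$ and leading coefficients $(-2)^k/k!$. By the Christoffel--Darboux formula, the particles have the projection kernel
\begin{equation}\label{kraw}
K(x,y)=\gamma\sqrt{w(x)w(y)}\ \frac{\cK_p(x)\cK_{p-1}(y)-\cK_{p-1}(x)\cK_p(y)}{x-y},\qquad \gamma=-\frac p2\binom M{p-1}^{-1}.
\end{equation}

\paragraph{The Wronskian.}
For $0<\Re x<M$, let
\[
q_k(x)=\frac1{\pi i}\int_1^{-1}(1-z)^x(1+z)^{M-x}z^{-k-1}\,dz,
\]
where the path lies in the upper half plane. For real $x$ and $k\ge0$, we have $\cK_k=\Re q_k$. Integration by parts gives
\[
(k+1)q_{k+1}=(M-2x)q_k-(M-k+1)q_{k-1}.
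\]
Hence, for real $x$,
\[
\Im(q_p\bar q_{p-1})=\binom{M+1}p\Im(q_0\bar q_{-1}).
\]
Here $\Re q_0=1$, and the beta integral gives $q_{-1}=2i/(\pi(M+1)w)$. It follows that
\[
f=\gamma\sqrt w\,q_p,\qquad g=\sqrt w\,q_{p-1}
\]
satisfy $\Im(f\bar g)=1/\pi$. They produce the kernel \eqref{kraw} in Lemma \ref{integrable}.

\paragraph{Saddle point analysis.}
Put $x=Mu$ and $\tau_M=p/M$, and let
\[
\phi(z)=u\log(1-z)+(1-u)\log(1+z)-\tau_M\log z .
\]
The critical points of $\phi$ solve $(1-\tau_M)z^2-(1-2u)z+\tau_M=0$. For real $u$ near $U$, they are complex conjugate, with modulus $R=(\tau_M/(1-\tau_M))^{1/2}$. Let $z_u$ be the one in the upper half plane.

We integrate from $1$ to $R$ along the real axis, then along the upper half of the circle $|z|=R$, and then from $-R$ to $-1$. On the circle, $\Re\phi$ is a strictly concave function of $\Re z$. It therefore has a unique maximum on the half circle, at $z_u$, and this maximum is nondegenerate. On the two segments, $\Re\phi$ is monotone and tends to $-\infty$ at $\pm1$.

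The saddle point method and Stirling's formula thus apply uniformly for $u$ in a small fixed complex disk around any point of $U$. They give
\[
\sqrt{w(x)}\,q_{p-j}(x)=M^{-3/4}e^{MG(u)}z_u^{\,j}\big(\beta(u)+O(M^{-1})\big),\qquad j=0,1,
\]
where $\beta$ is holomorphic with $|\beta|\asymp1$, and
\[
G(u)=\phi(z_u)-\tfrac12\big(u\log u+(1-u)\log(1-u)+\log2\big).
\]
For real $u$, the quadratic equation gives $|1-z_u|^2/|1+z_u|^2=u/(1-u)$. Hence
\[
G'(u)=i\arg\frac{1-z_u}{1+z_u}\in i(-\pi,0).
\]
We can therefore write $M^{-3/4}e^{MG(u)}=C_Me^{-i\pi F(x)}$, where $C_M>0$ is a constant and $F$ is holomorphic and real on the real axis. There $F'$ is bounded away from $0$ and $1$.

Since $\Im z_u\ge c$, the identity $\Im(f\bar g)=1/\pi$ forces $|\gamma|C_M^2\asymp1$. So Lemma \ref{integrable} applies on every window $W$ of length $\ell=cM$ centered in $MU$, if $c$ is small. Theorem \ref{thm2} gives $\sup_W\sigma h^W=\m(M)+\OP(1)$.

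\paragraph{Centering.}
Because $\|K-S_F\|_1\le C$, we have $\E h^W=O(1)$ uniformly on $W$. Therefore
\[
\cN_{\rm Az}-\E\cN_{\rm Az}=h^W+\av_W(\cN_{\rm Az}-\E\cN_{\rm Az})+O(1)\qquad\text{on }W .
\]
The average is a centered linear statistic with Lipschitz constant $1/\ell$. By \eqref{var}, \eqref{kraw} and orthogonality, its variance is at most $p(M-p+1)/(4\ell^2)\le C$. A bounded number of windows cover $MU$, which gives the upper bound in Theorem \ref{thm3}. One window contained in $MU$ gives the lower bound. \qed

\appendix
\section{Estimates for the circular unitary ensemble}

Let $Y$ be the CUE with $N$ points on $\R/N\Z$, and let $h(x)=\sum_{y\in Y}b((x-y)/N)$. Then $-\pi h$ is the imaginary part of the logarithm of the characteristic polynomial. The theorem of Chhaibi, Madaule and Najnudel \cite{CMN} states that, for $\sigma=\pm1$,
\begin{equation}\label{CMN}
\sup\sigma h=\m(N)+\OP(1).
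\end{equation}
We also need the following bound on a partition function.

\begin{proposition}\label{cue}
For $\sigma=\pm1$, $t\ge0$ and large $N$,
\[
\PP\Big(\int_0^Ne^{4\pi\sigma h(x)}dx>e^{4\pi(\m(N)+t)}\Big)\le Ce^{-ct}.
\]
\end{proposition}

The proof is the barrier argument for branching random walks (see for instance \cite{BDZ}), applied to Pr\"ufer phases as in \cite{CMN}. We begin with a ballot estimate, whose proof follows an idea used in \cite{DSW}.

\begin{lemma}\label{ballot}
Let $\eta_1,\eta_2,\ldots$ be independent and centered, with $\E\eta_i^2\ge c$ and $\E e^{|\eta_i|}\le C$. Let $\Sigma_k=\eta_1+\cdots+\eta_k$. For $a\ge0$,
\[
p_k:=\PP\big(\Sigma_i\le a+2\log(1+i)\text{ for all }i\le k\big)\le C(1+a)/\sqrt{1+k}.
\]
\end{lemma}

\begin{proof}
Let $f(i)=a+2\log(1+i)$, and let $T$ be the first $i$ with $\Sigma_i>f(i)$. We have
\[
\Sigma_T\le f(T)+2\log(1+T)+\sum_i(\eta_i-2\log(1+i))_+ ,
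\]
and the last sum has bounded mean. Optional stopping gives
\begin{align*}
\E[f(k)-\Sigma_k;T>k]&=\E[f(k);T>k]+\E[\Sigma_T;T\le k]\\
&\le C+a+4\,\E\log(1+\min(T,k))\le C+a+4\sum_{i=0}^{k-1}\frac{p_i}{1+i}.
\end{align*}
The left side is at least $\E[(-\Sigma_k)_+;T>k]$. By Harris' inequality, this is at least $p_k\,\E(-\Sigma_k)_+\ge c\sqrt k\,p_k$. Thus $u_k=\sqrt{1+k}\,p_k$ satisfies
\[
u_k\le C(1+a)+C\sum_{i<k}(1+i)^{-3/2}u_i ,
\]
and Gronwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cue}]
By reflection symmetry, we may take $\sigma=1$.

\emph{Pr\"ufer phases.} We use the representation of Killip and Nenciu \cite{KN}, in the form recalled in \cite[Section 1.1]{PZ}. Let $\gamma_0,\gamma_1,\ldots$ be independent and rotation invariant, with $|\gamma_k|^2\sim{\rm Beta}(1,k+1)$. Define recursively
\[
S_k(\theta)=-\sum_{j<k}\Im\log\big(1-\gamma_je^{i\Psi_j(\theta)}\big),\qquad \Psi_k(\theta)=(k+1)\theta+2S_k(\theta).
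\]
Each $\Psi_k$ is increasing, and $h$ can be realized so that $|\pi h(N\theta/2\pi)-S_{N-1}(\theta)|\le\pi/2$.

For fixed $\theta$, the summands of $S_k(\theta)$ are independent. The beta integral gives
\[
\E\,e^{a\Im\log(1-\gamma_k)}=\frac{\Gamma(k+2)^2}{|\Gamma(k+2+ia/2)|^2}=\prod_{l\ge k+2}\Big(1+\frac{a^2}{4l^2}\Big).
\]
Let $d=\lfloor\log N\rfloor$, $k_0=0$, and $k_j=\lfloor(N-1)e^{j-d}\rfloor$ for $1\le j\le d$. The logarithmic moment generating function of $S_{k_j}-S_{k_{j-1}}$ is $a^2/4+O(e^{-j})$ for $|a|\le3$, and this estimate can be differentiated in $a$. Its second derivative is bounded below for $|a|\le2$.

\emph{Change of measure.} Put
\[
v=1-\frac{3\log d}{4d}\in[\tfrac12,1],\qquad R_j(\theta)=S_{k_j}(\theta)-vj .
\]
Then $vd=\pi\m(N)+O(1)$. Fix $\theta$, and let $\QQ$ be the measure with density proportional to $e^{2vS_{N-1}(\theta)}$. Under $\QQ$, the sequence $R_j(\theta)$ is a walk as in Lemma \ref{ballot}, plus a bounded deterministic sequence. We have
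\[
e^{j(1-v^2)}\le e^{3j\log d/(2d)}\le Cj^{3/2}\qquad(1\le j\le d).
\]
Therefore every nonnegative function $\Phi$ of $R_1(\theta),\ldots,R_j(\theta)$ satisfies
\begin{equation}\label{tilt}
e^j\,\E\Phi\le Cj^{3/2}\,\E_\QQ[e^{-2vR_j}\Phi].
\end{equation}

\emph{The barrier.} Let $b_j=t+2\log(1+\min(j,d-j))$. For all real $x$ and $1\le j\le d$, we claim that
\begin{equation}\label{three}
\QQ\big(R_i\le b_i\text{ for all }1\le i<j,\ \ R_j\in[b_j-x,b_j-x+1]\big)\le C(1+t)(1+x_+)j^{-3/2}.
\end{equation}
Indeed, on this event
\[
R_i\le t+2\log(1+i),\qquad R_{j-i}-R_j\le x_++2\log(1+i)\qquad(1\le i\le j/3).
\]
These two conditions involve the first and the last third of the increments, and Lemma \ref{ballot} applies to each. Given those increments, the sum of the middle third must lie in a specified unit interval. This has probability $O(j^{-1/2})$ by the Berry--Esseen theorem, which proves \eqref{three}.

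Let $T$ be the first $j\le d$ such that $\sup_\theta R_j(\theta)>b_j$, and let $T=\infty$ if there is none. Suppose that $T=j$. Since $\Psi_{k_j}$ is increasing, one of $k_j+1\asymp e^j$ fixed equally spaced angles satisfies $R_j>b_j-\pi$. It also satisfies $R_i\le b_i$ for $1\le i<j$. We apply \eqref{tilt} and \eqref{three} and sum over integers $x\le4$ to obtain
\[
\PP(T=j)\le C(1+t)e^{-2vb_j}\le C(1+t)e^{-t}(1+\min(j,d-j))^{-2}.
\]
Hence $\PP(T<\infty)\le C(1+t)e^{-t}$.

Finally, we use \eqref{tilt} and \eqref{three} with $j=d$. Since $b_d=t$ and $2\le4-2v\le3$, they give
\[
N\,\E\big[e^{4R_d(\theta)};T=\infty\big]\le C(1+t)\sum_{x=1}^\infty(1+x)e^{(4-2v)(t-x+1)}\le C(1+t)e^{3t}.
\]
On the other hand,
\[
\int_0^Ne^{4\pi h(x)}dx\le Ce^{4\pi\m(N)}\,N\int_0^{2\pi}e^{4R_d(\theta)}d\theta .
\]
Markov's inequality now bounds the probability in the proposition by $C(1+t)e^{-t}$.
\end{proof}

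\begin{thebibliography}{99}
\small
\bibitem{BS} L.V. Bogachev and Z. Su, Gaussian fluctuations of Young diagrams under the Plancherel measure, \emph{Proc. R. Soc. A} \textbf{463} (2007).
\bibitem{BOO} A. Borodin, A. Okounkov and G. Olshanski, Asymptotics of Plancherel measures for symmetric groups, \emph{J. Amer. Math. Soc.} \textbf{13} (2000).
\bibitem{BLZ} P. Bourgade, P. Lopatto and O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, arXiv:2312.13335.
\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, Convergence in law of the maximum of nonlattice branching random walk, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{52} (2016).
\bibitem{CC1} C. Charlier and T. Claeys, Large gap asymptotics for Airy kernel determinants with discontinuities, \emph{Comm. Math. Phys.} \textbf{375} (2020).
\bibitem{CC2} C. Charlier and T. Claeys, Global rigidity and exponential moments for soft and hard edge point processes, arXiv:2002.03833.
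\bibitem{CMN} R. Chhaibi, T. Madaule and J. Najnudel, On the maximum of the C$\beta$E field, \emph{Duke Math. J.} \textbf{167} (2018).
\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert and C. Webb, How much can the eigenvalues of a random Hermitian matrix fluctuate?, \emph{Duke Math. J.} \textbf{170} (2021).
\bibitem{DSW} D. Denisov, A. Sakhanenko and V. Wachtel, First-passage times for random walks with nonidentically distributed increments, \emph{Ann. Probab.} \textbf{46} (2018).
\bibitem{FHK} Y.V. Fyodorov, G.A. Hiary and J.P. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, \emph{Phys. Rev. Lett.} \textbf{108} (2012).
\bibitem{FLD} Y.V. Fyodorov and P. Le Doussal, Statistics of extremes in eigenvalue-counting staircases, arXiv:2001.04135.
\bibitem{HP} D. Holcomb and E. Paquette, The maximum deviation of the Sine$_\beta$ counting process, \emph{Electron. Commun. Probab.} \textbf{23} (2018).
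\bibitem{IO} V. Ivanov and G. Olshanski, Kerov's central limit theorem for the Plancherel measure on Young diagrams, in \emph{Symmetric Functions 2001}, Kluwer, 2002.
\bibitem{J1} K. Johansson, Discrete orthogonal polynomial ensembles and the Plancherel measure, \emph{Ann. of Math.} \textbf{153} (2001).
\bibitem{J2} K. Johansson, Non-intersecting paths, random tilings and random matrices, \emph{Probab. Theory Related Fields} \textbf{123} (2002).
\bibitem{KN} R. Killip and I. Nenciu, Matrix models for circular ensembles, \emph{Int. Math. Res. Not.} (2004).
\bibitem{LR} J.C. Lagarias and B. Rodgers, Band-limited mimicry of point processes by point processes supported on a lattice, \emph{Ann. Appl. Probab.} \textbf{31} (2021).
\bibitem{LNPZ} G. Lambert, J. Najnudel, E. Paquette and O. Zeitouni, The mass of the critical C$\beta$E chaos, arXiv:2611.38764.
\bibitem{LS} B.F. Logan and L.A. Shepp, A variational problem for random Young tableaux, \emph{Adv. Math.} \textbf{26} (1977).
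\bibitem{Ly} R. Lyons, Determinantal probability measures, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{98} (2003).
\bibitem{MO} J. M{\o}ller and E. O'Reilly, Couplings for determinantal point processes and their reduced Palm distributions with a view to quantifying repulsiveness, \emph{J. Appl. Probab.} \textbf{58} (2021).
\bibitem{OR} A. Okounkov and N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, \emph{J. Amer. Math. Soc.} \textbf{16} (2003).
\bibitem{NIST} F.W.J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.
\bibitem{PZ} E. Paquette and O. Zeitouni, The extremal landscape for the C$\beta$E ensemble, arXiv:2209.06743.
\bibitem{Tao} T. Tao, The alternative hypothesis for unitary matrices, blog post, 2019.
\bibitem{VK} A.M. Vershik and S.V. Kerov, Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux, \emph{Soviet Math. Dokl.} \textbf{18} (1977).
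\end{thebibliography}

\end{document}
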